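\documentclass[12pt,leqno,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{que}[thm]{Question}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{{\bf R}}
\newcommand{\E}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}

\title[SRB measures of typical maps]
{On the dimension and absolute continuity of SRB measures for typical smooth maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Kaplan--Yorke conjecture predicts that the dimension of an SRB measure of a
typical smooth map is equal to its Lyapunov dimension.
We prove this for $C^\infty$ maps of closed manifolds of any dimension, invertible or not,
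and we show that the measure is absolutely continuous if the sum of its Lyapunov exponents is positive.
Both statements hold at every parameter of a typical finite dimensional family.
\end{abstract}

\maketitle

Let $M$ be a closed Riemannian manifold of dimension $d$ and let $f:M\to M$ be a $C^\infty$ map.
Let $\mu$ be an ergodic invariant probability measure.
We always assume that $\log|\det Df|$ is $\mu$-integrable, which is automatic if $f$ has no critical points.
We write $\lambda_1\ge\ldots\ge\lambda_d$ for the Lyapunov exponents.
The measure $\mu$ is called an SRB measure if $\lambda_1>0$ and its conditional measures on unstable
manifolds are absolutely continuous.
(For non-invertible maps, this is understood in the natural extension, see \cite{QXZ}.)

SRB measures are the standard model for the statistics of a chaotic attractor.
They are smooth in the unstable directions by definition.
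Their structure in the other directions is the subject of the next two questions.
\begin{que}\label{qu:dim}
What is the dimension of $\mu$?
\end{que}
\begin{que}\label{qu:ac}
When is $\mu$ absolutely continuous with respect to the volume on $M$?
\end{que}

We write $\dim\mu=D$ if $\log\mu(B(x,r))/\log r\to D$ as $r\to0$ for $\mu$-almost every $x$.
Let $k\le d$ be the largest integer with $\lambda_1+\ldots+\lambda_k\ge0$.
The Lyapunov dimension of $\mu$ is
\[
\dim_L\mu=k+\frac{\lambda_1+\ldots+\lambda_k}{|\lambda_{k+1}|}
\]
if $k<d$, and it is $d$ if $k=d$.
It is always an upper bound for the dimension \cite{DO,Led}.
The conjecture of Kaplan and Yorke \cite{KY,FKYY}, in the form given by Eckmann and Ruelle \cite{ER},
is that $\dim\mu=\dim_L\mu$ for the SRB measures of typical systems.

The simplest test case is due to Alexander and Yorke \cite{AY}.
It is the fat baker's map $(x,y)\mapsto(2x\bmod1,\lambda y\pm1)$, where $\lambda\in(1/2,1)$ and the sign is given by
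the first binary digit of $x$.
Its natural measure is the product of the Lebesgue measure and the Bernoulli convolution $\nu_\lambda$,
so the two questions become the classical problems about $\nu_\lambda$.
The Kaplan--Yorke formula says that $\dim\nu_\lambda=1$.
This fails if $\lambda^{-1}$ is a Pisot number, but it holds for almost all $\lambda$ by Solomyak \cite{Sol},
outside a set of dimension $0$ by Hochman \cite{Hoc}, and for all transcendental $\lambda$ by Varj\'u \cite{Var}.
The dimension of every self-similar measure on the line has recently been determined in \cite{KK,OAI}.

Much less is known for nonlinear maps.
The formula holds for all surface diffeomorphisms by Young \cite{You}.
Ledrappier and Young \cite{LY2} proved it in all dimensions for compositions of independent random
diffeomorphisms with sufficiently rich noise.
It has also been established for typical members of certain skew product families \cite{KMY,GH}, and there are analogues for affine
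and for some nonlinear iterated function systems \cite{Fal,JPS,FS}.
Concerning Question \ref{qu:ac}, Tsujii \cite{Ts1,Ts2} proved that $\lambda_1+\lambda_2>0$ implies absolute
continuity for generic partially hyperbolic maps of surfaces.
To our knowledge, both questions have remained open for typical maps in general.

We answer them without any assumption of uniform hyperbolicity or domination.
Zero exponents and critical points are allowed.
In Section \ref{sc:random}, we define an explicit compactly supported probability measure $\PP$ on the group of $C^\infty$
diffeomorphisms of $M$.
Its support can be placed in any given neighbourhood of the identity.

\begin{thm}\label{th:dim}
Let $g_\tau$, $\tau\in[0,1]^p$, be a $C^\infty$ family of maps of $M$.
Then the following holds for $\PP$-almost every $\Phi$.
For every $\tau$ and every ergodic SRB measure $\mu$ of $g_\tau\circ\Phi$, we have
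\[
\dim\mu=\dim_L\mu.
\]
\end{thm}

\begin{thm}\label{th:ac}
In the same setting, the following also holds for $\PP$-almost every $\Phi$.
For every $\tau$, every ergodic SRB measure of $g_\tau\circ\Phi$ with $\lambda_1+\ldots+\lambda_d>0$
is absolutely continuous.
\end{thm}

Applied to a constant family, Theorem \ref{th:dim} proves the Kaplan--Yorke conjecture for $C^\infty$ maps.
Here ``typical'' has the meaning of prevalence \cite{HSY}, with composition in place of addition.
The statement for families shows that the exceptional maps have infinite codimension.
The existence of the limit defining $\dim\mu$ is part of the conclusion.
The threshold in Theorem \ref{th:ac} is sharp, because $\dim_L\mu<d$ if the sum of the exponents is negative.

The proof of Theorem \ref{th:dim} needs absolute continuity only along some smooth expanding curves.
It therefore applies to the Gibbs $u$-states of a partially hyperbolic diffeomorphism \cite{PS}, that is, to the invariant measures
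that are absolutely continuous along the strong unstable foliation.

\begin{cor}\label{cr:gibbs}
Suppose that the maps $g_\tau$ are diffeomorphisms.
Then for $\PP$-almost every $\Phi$ and every $\tau$ such that $g_\tau\circ\Phi$ is partially hyperbolic,
all ergodic Gibbs $u$-states of $g_\tau\circ\Phi$ are SRB measures.
\end{cor}

Conclusions of this type were obtained for certain Anosov systems in \cite{Katz,ALMS} under explicit non-integrability conditions.
Our results give no such criterion for an individual map, and they say nothing new about Bernoulli convolutions themselves.
We do not address the existence of SRB measures, nor flows, nor maps of finite smoothness.

The idea of the proof is to make a single random map behave like the independent random maps of \cite{LY2}.
The diffeomorphism $\Phi$ is built from independent bumps at all scales.
To study orbits of length $N$, we use the bumps of radius $2^{-\sqrt N}$.
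Their amplitude is $e^{-o(N)}$, so their smallness does not affect exponential rates.
We estimate the probability that $q$ orbits all end in a given ball of radius $r$, adding one orbit at a time.
Consider the last time at which the new orbit passes through a bump that is visited on no other occasion.
This bump acts as fresh noise.
From then on, the orbit mostly copies pieces of the previous orbits, which leaves it very few itineraries.
For each itinerary, Yomdin's theory bounds the volume of the set of points that reach the ball by roughly $r^{\dim_L\mu}$.
Since $q$ is arbitrary, the resulting estimate survives a union bound over all parameters and all initial curves.
For Theorem \ref{th:ac}, we perturb the derivative, too, and we use a theorem of De Philippis and Rindler \cite{DR} on singular measures.

Several of these ideas have precedents.
Perturbing at one non-recurrent point of an orbit is central to the work of Kaloshin and Hunt \cite{KH} on periodic points.
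Tsujii \cite{Ts1,Ts2} obtained high codimension by treating many inverse branches at once, and he derived
absolute continuity from the transversality of their unstable directions.
Yomdin's theory was applied to SRB measures by Burguet \cite{Bur}.

Section \ref{sc:prelim} collects the tools.
Theorem \ref{th:dim} and Corollary \ref{cr:gibbs} are proved in Section \ref{sc:dim}, and Theorem \ref{th:ac} in Section \ref{sc:ac}.

\section{Preliminaries}\label{sc:prelim}

We embed $M$ isometrically in a Euclidean space.
This is used to measure higher derivatives and to compare derivatives at nearby points.
We write $\hat\mu$ for the natural extension of $\mu$, which is an ergodic measure on the space of
two-sided orbits $\hat x=(x_n)$.

Let $\alpha_1\ge\ldots\ge\alpha_d$ be the singular values of a linear map $A$.
For $s\in[1,d]$ and $k=\lfloor s\rfloor$, we put
\[
\phi^s(A)=\alpha_1\cdots\alpha_k\alpha_{k+1}^{s-k},
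\]
with the convention $\phi^d(A)=|\det A|$.

\subsection{The random diffeomorphism}\label{sc:random}

Fix a smooth function $\chi$ on $\R^d$ that equals $1$ on $B(0,2)$ and vanishes outside $B(0,3)$.
For each sufficiently large integer $\ell$, choose a maximal $2^{-\ell}$-separated set $Z_\ell\subset M$.
A \emph{bump} of level $\ell$ with centre $z$ is a pair $b=(\ell,z)$ with $z\in Z_\ell$.
Given a vector $v$ and a matrix $A$ with entries in $[-1,1]$, we put $a_b=(v,A)$ and define the vector field
\[
X_b(u)=\theta\,2^{-\ell^{3/2}}\chi(2^\ell u)(v+Au)
\]
in normal coordinates at $z$.
Here $\theta>0$ is a small constant.
For $a=(a_b)_b$, let
\[
X_a=\sum_bX_b,\qquad\Phi_a(x)=\exp_x(X_a(x)).
\]
The supports at a given level have bounded overlap, so level $\ell$ contributes
$O_J(\theta2^{J\ell-\ell^{3/2}})$ to the $C^J$ norm of $X_a$.
Hence, for small $\theta$, the maps $\Phi_a$ form a compact set of $C^\infty$ diffeomorphisms close to the identity.
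We take the $a_b$ independent and uniformly distributed, and $\PP$ is the law of $\Phi_a$.

\begin{lem}\label{lm:noise}
Let $b=(\ell,z)$, let $a'$ be obtained from $a$ by replacing $a_b$ with $0$, and let $\Psi=\Phi_{a'}^{-1}\circ\Phi_a$.
Then $\Phi_a=\Phi_{a'}$ outside $B(z,3\cdot2^{-\ell})$, and $\|D\Psi\|,\|D\Psi^{-1}\|\le2$.

Fix $a'$ and a point $x$ with $\dist(x,z)\le2^{-\ell}$.
Then the random pair $(y,Q)=(\Psi(x),D\Psi(x))$ has density at most $2^{O(\ell^{3/2})}$
with respect to the volume in $y$ and the Lebesgue measure in $Q\in{\rm Hom}(T_xM,T_yM)$.
In particular, $y$ has density at most $2^{O(\ell^{3/2})}$.
\end{lem}

\begin{proof}
The first part is clear for small $\theta$.
The $1$-jet of $X_a$ at $x$ is an affine function of $a_b$ with determinant comparable to
$(\theta2^{-\ell^{3/2}})^{d+d^2}$.
The $1$-jet of $\Psi$ at $x$ is a uniformly bi-Lipschitz function of the $1$-jet of $X_a$, because
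$\exp_x$ is a diffeomorphism near $0$ and the maps $\Phi_{a'}^{\pm1}$ are bounded in $C^2$.
\end{proof}

From now on, the family $g_\tau$ is fixed, and $\cF$ is the set of all maps $g_\tau\circ\Phi_a$.
It is bounded in $C^J$ for every $J$.
All constants may depend on $\cF$.
We fix a common Lipschitz constant $K\ge e$ for its elements, and we put
\[
\rho_N=2^{-\lceil\sqrt N\rceil}.
\]

\subsection{Orbits that follow other orbits}\label{sc:Yomdin}

We call a map $\sigma$ on $[0,1]^k$ \emph{$J$-bounded} if its derivatives of orders $1,\ldots,J$ have norm at most $1$.
The reparametrization lemma of Yomdin and Gromov \cite{Yom,Gro} is the following statement.
Let $k\le d$, let $\sigma:[0,1]^k\to\R^d$ be $J$-bounded, and let $F$ be an $\R^d$-valued map, defined near the image of $\sigma$,
whose derivatives of orders $1,\ldots,J$ are bounded by some $A\ge1$.
Then the preimage of the unit ball under $F\circ\sigma$ is covered by the images of at most $C(d,J)A^{k/J}$
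smooth maps $\psi:[0,1]^k\to[0,1]^k$ such that $F\circ\sigma\circ\psi$ is $J$-bounded.

We need a version of Yomdin's volume estimate in which the last ball is small.

\begin{thm}\label{th:Yomdin}
For every $\e>0$, there are $J$, $\delta>0$ and $C$ with the following property.
Let $h\in\cF$, $z_0,\ldots,z_m\in M$ and $0<r\le\delta$, and consider the tube
\[
T=\{y:\dist(h^iy,z_i)\le\delta\text{ for }0\le i<m,\ \dist(h^my,z_m)\le r\}.
\]
Then for every $1\le k\le d$ and every $J$-bounded $\sigma:[0,1]^k\to M$, we have
\begin{equation}\label{eq:Yomdin}
\int_{\sigma^{-1}(T)}\Jac(h^m\circ\sigma)\le Ce^{\e m}r^{k-\e}.
\end{equation}
Moreover, for all $s\in[1,d]$ and $A>0$, we have
\begin{equation}\label{eq:tube}
\vol\{y\in T:\phi^s(Dh^m(y))\ge A\}\le Ce^{\e m}r^{s-\e}A^{-1}.
\end{equation}
\end{thm}

\begin{proof}
Let $L$ be a large integer.
Near each $z_i$, we use normal coordinates dilated by $\delta^{-1}$.
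We cut $[0,1]^k$ into $O_{\delta,J}(1)$ cubes on which $\sigma$, after rescaling, is $J$-bounded in the coordinates at $z_0$.
Here and below, pieces that miss $\sigma^{-1}(T)$ are discarded.

We apply the reparametrization lemma successively with $F=h^L$, read in the coordinates at $z_i$ and $z_{i+L}$
for $i=0,L,2L,\ldots$.
The last step may be shorter.
If $\delta$ is small in terms of $J$ and $L$, then the derivatives of $F$ are bounded by $2K^L$.
After reaching $z_m$, we apply the lemma $\lfloor L^{-1}\log_2(\delta/r)\rfloor$ more times with $F(u)=2^Lu$.
The number of pieces at the end is at most a constant times
\[
\big(C(d,J)(2K^L)^{d/J}\big)^{(m+\log_2(1/r))/L}.
\]
This is at most $e^{\e m}r^{-\e}$ if we choose first $J$ and then $L$ large enough.
The image of each piece in $M$ has $k$-volume $O(r^k)$, counted with multiplicity.
The area formula now gives \eqref{eq:Yomdin}.

If $\phi^s(Dh^m(y))\ge A$, then $\|\wedge^kDh^m(y)\|\ge Ar^{k-s}$ for $k=\lfloor s\rfloor$ or for $k=\lceil s\rceil$.
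Indeed, $\phi^s$ is a weighted geometric mean of these two norms, and the same mean of the numbers $r^{k-s}$ is $1$.
Cover $M$ by finitely many $J$-bounded coordinate cubes.
At a point $y$ as above, the Jacobian of $h^m$ along one of the coordinate $k$-planes is at least a constant times $Ar^{k-s}$.
We obtain \eqref{eq:tube} by applying \eqref{eq:Yomdin} on each coordinate $k$-plane and using Fubini's theorem.
\end{proof}

The next result is the only consequence of this theorem that enters our probabilistic estimates.

\begin{prp}\label{pr:follow}
For every $\e\in(0,1)$, there are $J$ and $\eta,\delta>0$ such that the following holds for every $q$ and all
$N\ge N_0(\e,q)$.
Let $h\in\cF$, $m\le N$, $z\in M$, $0<r\le\delta$, and let $\Omega\subset M$ have at most $qN$ elements.
Denote by $W(h,\Omega,m,z,r)$ the set of points $y$ such that $\dist(h^my,z)\le r$, and $\dist(h^iy,\Omega)\le5\rho_N$ for
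all but at most $\eta N+1$ indices $0\le i<m$.
Then this set $W$ satisfies
\begin{align}
\vol\{y\in W:\phi^s(Dh^m(y))\ge A\}&\le e^{3\e N}r^{s-\e}A^{-1},\label{eq:follow1}\\
|\{t:\gamma(t)\in W,\ \|(h^m\circ\gamma)'(t)\|\ge A\}|&\le e^{3\e N}A^{-1}\label{eq:follow2}
\end{align}
for all $s\in[1,d]$, all $A>0$ and all $J$-bounded curves $\gamma:[0,1]\to M$.
\end{prp}

\begin{proof}
Take $J$ and $\delta$ from Theorem \ref{th:Yomdin} and fix a finite $\delta$-dense set $Z\subset M$.
Let $L$ be the largest integer with $5\rho_NK^L\le\delta$, so that $L$ is comparable to $\sqrt N$.

Given $y\in W$, we construct a tube containing it, starting at $i=0$.
If $h^iy$ is within $5\rho_N$ of some $\omega\in\Omega$, we put $z_{i+l}=h^l\omega$ for $0\le l<L$ and move on to $i+L$.
Otherwise, we choose $z_i\in Z$ within $\delta$ of $h^iy$ and move on to $i+1$.
We stop as soon as $z_0,\ldots,z_{m-1}$ are defined, and we put $z_m=z$.

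There are at most $N/L+1$ steps of the first kind and at most $\eta N+1$ steps of the second kind.
The tube is determined by the times of the latter and by the points chosen.
Thus $W$ is covered by at most
\[
(qN)^{N/L+1}\sum_{i\le\eta N+1}\binom Ni|Z|^i
\]
tubes.
This is at most $e^{\e N}$ if $\eta$ is small in terms of $\e$ and $|Z|$, and $N$ is large.
It remains to apply Theorem \ref{th:Yomdin} to each tube.
\end{proof}

\subsection{Measures that are smooth along curves}\label{sc:curves}

A \emph{family of curves for $\mu$} consists of $C^\infty$ curves $\gamma_w:[0,1]\to M$, depending measurably on a point $w$ of
a probability space, and a measurable set $\Lambda$ of pairs $(w,t)$ of positive measure, such that the image $\sigma$
of the measure $1_\Lambda\,dw\,dt$ under $(w,t)\mapsto\gamma_w(t)$ satisfies $\sigma\ll\mu$.
We say that $\mu$ is \emph{smooth along curves} if there is such a family with
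\[
\liminf_{n\to\infty}\frac1n\log\|(f^n\circ\gamma_w)'(t)\|>0\qquad\text{for all }(w,t)\in\Lambda.
\]

Every SRB measure has this property.
Indeed, the local unstable manifolds of a $C^\infty$ map are $C^\infty$ discs depending measurably on $\hat x$.
We slice them along one of the coordinate directions, we restrict to the set where the conditional density is positive,
and we use Fubini's theorem.
Using all coordinate directions, we get finitely many families for $\mu$ whose tangent vectors span the
unstable space $E^u(\hat x)$ for $\hat\mu$-almost every $\hat x$.
Gibbs $u$-states are smooth along curves for the same reason.

If $\mu$ is smooth along curves, we may shrink $\Lambda$ so that, for some numbers $K_j$, $n_0$ and some rational $c\in(0,1)$,
\begin{equation}\label{eq:uniform}
\|\gamma_w^{(j)}\|_\infty\le K_j\quad\text{and}\quad\|(f^n\circ\gamma_w)'(t)\|\ge e^{4cn}
\end{equation}
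for all $j\ge1$, $n\ge n_0$ and $(w,t)\in\Lambda$.

\subsection{Recurrence}\label{sc:recurrence}

We say that a point $x$ is \emph{$(N,\eta,\kappa)$-separated} for $f$ if all but at most $\eta N$ indices $0\le j<N$ satisfy
\[
\dist(f^jx,f^ix)>5\kappa\rho_N\qquad\text{for all }0\le i<N,\ i\ne j.
\]
We use the theorem of Ornstein and Weiss \cite{OW}: in an ergodic process with finite alphabet and entropy $H$, the initial word of
length $m$ almost surely first reappears at time $e^{(H+o(1))m}$.
The passage from words to balls below is as in \cite{STV}.

\begin{lem}\label{lm:recurrence}
Let $f\in\cF$, let $\mu$ be ergodic and smooth along curves, and let $\eta,\kappa>0$.
Then for $\hat\mu$-almost every $\hat x$, the point $x_{-N}$ is $(N,\eta,\kappa)$-separated for all large $N$.
\end{lem}

\begin{proof}
Assume \eqref{eq:uniform} and take $\delta$ from Theorem \ref{th:Yomdin} with $\e=c$.
Choose a finite partition into sets of diameter less than $\delta$ such that the $u$-neighbourhood of their boundaries has $\mu$-measure $O(u)$.
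The partition generated by a cover with small balls has this property for almost every choice of the radii.
By \eqref{eq:Yomdin} and \eqref{eq:uniform}, every cylinder of length $n+1$ has $\sigma$-measure $O(e^{-3cn})$.
Since $\sigma\ll\mu$, the Shannon--McMillan--Breiman theorem shows that the partition has positive entropy.

By the Borel--Cantelli lemma, for almost every $x$, the distance of $f^ix$ from the boundaries is at least
a constant (depending on $x$) times $(i+1)^{-2}$.
Therefore, for large $n$, all points within $10\kappa\rho_n$ of $x$ have the same itinerary as $x$ for
$\lfloor\sqrt n/(2\log K)\rfloor$ steps.
By the theorem of Ornstein and Weiss, this itinerary does not reappear up to time $n$ if $n$ is large.
Hence the set
\[
V=\{x:\dist(x,f^jx)\le10\kappa\rho_n\text{ for some }n\ge n_1\text{ and }1\le j\le n\}
\]
has measure less than $\eta/2$ for a suitable $n_1$.
By the ergodic theorem, for almost every $\hat x$ and all large $N$, fewer than $\eta N/2$ indices $j\in[-N,-1]$ have $x_j\in V$.

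Suppose that $x_j\notin V$ and $\dist(x_j,x_i)\le5\kappa\rho_N$ for some $i\ne j$ in this range.
Then $i<j$ and $x_i\in V$.
Two such indices $j<j'$ cannot share the same $i$, because then $x_j$ would be in $V$.
So there are fewer than $\eta N/2$ such indices $j$, and the lemma follows.
\end{proof}

\subsection{The upper bound}\label{sc:upper}

The following is essentially due to Douady and Oesterl\'e \cite{DO} and Ledrappier \cite{Led}.
We include their covering argument, since we need the bound for the upper limit.

\begin{thm}\label{th:upper}
If $\mu$ is ergodic, then for $\mu$-almost every $x$,
\[
\limsup_{r\to0}\frac{\log\mu(B(x,r))}{\log r}\le\dim_L\mu.
\]
\end{thm}

\begin{proof}
The left hand side does not increase when $x$ is replaced by $fx$, so it is constant almost everywhere.
On a compact set, it is almost everywhere at most the upper box dimension of the set.
It is therefore enough to find compact sets of positive measure whose upper box dimension is at most $\dim_L\mu+o(1)$.

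We may assume that $\dim_L\mu<d$.
Put $\beta=|\lambda_{k+1}|$ with $k$ as in the definition of $\dim_L\mu$, and note that
\begin{equation}\label{eq:beta}
\sum_i\max(\lambda_i+\beta,0)=\beta\dim_L\mu.
\end{equation}
Let $u(x)=\sum_i\log^+(e^{\beta L}\alpha_i(Df^L(x)))$ and $I=\int u\,d\mu$.
Then $I/(\beta L)\to\dim_L\mu$ as $L\to\infty$.

For $r\le r_0(L)$, the function $u$ varies by at most $1$ on $B(x,r)$, and $f^L(B(x,r))$ is covered by at most $Ce^{u(x)}$ balls of radius $e^{-\beta L}r$,
where $C$ depends only on $d$.
We call these the children of $B(x,r)$.
Start with a finite cover of $M$ by balls of radius $r_0$, each with weight $1$, and divide the weight of every ball equally among its children.
If
\begin{equation}\label{eq:birk}
u(x_{-L})+u(x_{-2L})+\ldots+u(x_{-nL})\le n(I+1),
\end{equation}
then $x_0$ lies in a ball of generation $n$ with weight at least $(Ce^{I+2})^{-n}$.
There are $O((Ce^{I+2})^n)$ such balls, and their radius is $r_0e^{-\beta Ln}$.
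By the ergodic theorem, \eqref{eq:birk} holds for all $n\ge n_0$ on a compact set of positive $\hat\mu$-measure, for some $n_0$.
The projection of this set to $M$ has upper box dimension at most $(I+2+\log C)/(\beta L)$.
\end{proof}

\subsection{Preimages and singular measures}\label{sc:singular}

The last two results are needed only for Theorem \ref{th:ac}.
Let $\pi(x)$ be the mass of the point $x$ in the conditional measure of $\mu$ on the fibre $f^{-1}(fx)$.
The folding entropy of $\mu$ is $-\int\log\pi\,d\mu\in[0,\infty]$.

\begin{thm}\label{th:folding}
The folding entropy of an ergodic SRB measure is at least $\lambda_1+\ldots+\lambda_d$.
\end{thm}

This combines two known results.
The entropy of an SRB measure is the sum of its positive exponents \cite{Liu1,QXZ}.
The entropy of any ergodic measure is at most its folding entropy minus the sum of its negative exponents.
The latter was proved by Liu \cite{Liu2} under a condition on the critical set, and by Liao and Wang \cite{LW} in general.

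\begin{thm}\label{th:DR}
Let $\mu$ be singular with respect to the volume.
Then there is a Borel field of unit covectors $\xi_x\in T_x^*M$ such that every family of curves for $\mu$ satisfies
$\xi_{\gamma_w(t)}(\gamma_w'(t))=0$ for almost every $(w,t)\in\Lambda$.
\end{thm}

To see this, we work in a chart.
Alberti and Marchese \cite{AM} associate to $\mu$ a Borel field of subspaces $V(\mu,x)$, the decomposability bundle.
By its definition, it contains almost every tangent vector of every family of curves for $\mu$.
They prove \cite[Theorem 1.1]{AM} that every Lipschitz function is differentiable along $V(\mu,x)$ at $\mu$-almost every $x$.
De Philippis and Rindler \cite[Theorem 1.14]{DR} prove that a measure on $\R^d$ is absolutely continuous if all Lipschitz functions are
differentiable almost everywhere with respect to it.
We apply this to the restriction of $\mu$ to the set where $V(\mu,x)=\R^d$, and we find that this set is $\mu$-null.
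We can then choose $\xi_x$ vanishing on $V(\mu,x)$.

\section{Proof of Theorem \ref{th:dim}}\label{sc:dim}

The main estimate involves only finite orbits and no invariant measure.
Fix $s\in[1,d]$ and $c,\e\in(0,1)$, let $\eta$ be as in Proposition \ref{pr:follow}, and put $r=r_N=e^{-cN/d}$.
For $f\in\cF$ and $\kappa\in\{1,2\}$, let $R_{N,\kappa}(f)$ be the set of $(N,\eta,\kappa)$-separated points $x$ such that
\[
\phi^s(Df^{N-j}(f^jx))\ge\kappa e^{-\e N}\qquad\text{for all }0\le j<N.
\]
For a curve $\gamma$ and a point $z$, let $E_\kappa(f,\gamma,z)$ be the set of $t\in[0,1]$ with
\[
\gamma(t)\in R_{N,\kappa}(f),\qquad\|(f^N\circ\gamma)'(t)\|\ge\kappa e^{cN},\qquad\dist(f^N\gamma(t),z)\le\frac{2r}\kappa.
\]
Finally, let $\Gamma_N(J)$ be the set of curves $\gamma:[0,1]\to M$ with $\|\gamma^{(j)}\|_\infty\le e^{-jcN}$ for $1\le j\le J$.

\begin{prp}\label{pr:main}
There is $J$ such that the following holds for almost every $a$.
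For all large $N$, and for all $\tau$, all $\gamma\in\Gamma_N(J)$ and all $z\in M$, we have
\[
|E_2(g_\tau\circ\Phi_a,\gamma,z)|\le e^{7\e N}r^s.
\]
\end{prp}

\begin{proof}
We take $J$ at least as large as in Proposition \ref{pr:follow}.
First we fix $\tau$, $\gamma$ and $z$, and we write $f_a=g_\tau\circ\Phi_a$, $E_a=E_1(f_a,\gamma,z)$ and $Y=|E_a|$.
We claim that
\begin{equation}\label{eq:moment}
\E Y^q\le e^{6\e N}r^s\,\E Y^{q-1}
\end{equation}
for every $q\ge1$, provided $N$ is large in terms of $q$, $c$ and $\e$.

The left hand side is the measure of the set of tuples $(a,t_1,\ldots,t_q)$ with $t_1,\ldots,t_q\in E_a$.
For such a tuple, put
\[
x_j=f_a^j\gamma(t_q),\qquad\Omega=\{f_a^j\gamma(t_i):1\le i<q,\ 0\le j<N\}.
\]
We call an index $0\le j<N$ \emph{free} if $x_j$ is at distance more than $5\rho_N$ from $\Omega$ and from
every $x_i$ with $0\le i<N$, $i\ne j$.
Since $x_0$ is $(N,\eta,1)$-separated, all but at most $\eta N$ of the indices that are not free satisfy $\dist(x_j,\Omega)\le5\rho_N$.

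\emph{Tuples without a free index.}
In this case, $\gamma(t_q)\in W(f_a,\Omega,N,z,2r)$, and this set does not depend on $t_q$.
By \eqref{eq:follow2}, the possible values of $t_q$ have measure at most $e^{3\e N-cN}\le e^{3\e N}r^s$.
These tuples contribute at most $e^{3\e N}r^s\,\E Y^{q-1}$.

\emph{Tuples with a free index.}
Let $j$ be the last free index, and let $b$ be a bump of level $\lceil\sqrt N\rceil$ whose centre is within $\rho_N$ of $x_j$.
There are $e^{o(N)}$ possibilities for $(j,b)$, and we fix one.
Let $a'$ and $\Psi$ be as in Lemma \ref{lm:noise}, and put $h=f_{a'}$ and $m=N-j$.
The points of $\Omega$ and the points $x_i$ with $i\ne j$, $i<N$, are at distance more than $4\rho_N$ from the centre of $b$.
Near each of them, $f_a$ agrees with $h$.

Consider the condition that $t_1,\ldots,t_{q-1}\in E_a$ and that $\Omega$ is at distance more than $4\rho_N$ from the centre of $b$.
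If it holds for one value of $a_b$, then it holds for all values, with the same $\Omega$,
because the orbits involved and the derivatives along them do not change.
The set of $(a',t_1,\ldots,t_q)$ satisfying this condition therefore has measure at most $\E Y^{q-1}$.
We fix these variables and estimate the probability with respect to $a_b$.

For the tuples under consideration, $x_j=h^j\gamma(t_q)$, and this point does not depend on $a_b$.
Put $y=\Psi(x_j)$ and $Q=D\Psi(x_j)$.
Since $f_a=h\circ\Psi$, we have
\begin{equation}\label{eq:broken}
h^iy=x_{j+i}\quad(1\le i\le m),\qquad Df_a^m(x_j)=Dh^m(y)\,Q.
\end{equation}
No index after $j$ is free.
Hence
\[
y\in W(h,\Omega,m,z,2r)\qquad\text{and}\qquad\phi^s(Dh^m(y))\ge2^{-d}e^{-\e N}.
\]
These two conditions define a set that does not depend on $a_b$.
By \eqref{eq:follow1} and $r^{-\e}\le e^{\e N}$, its volume is $O(e^{5\e N}r^s)$.
By Lemma \ref{lm:noise}, the density of $y$ is at most $2^{O(N^{3/4})}=e^{o(N)}$.
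Summing over $(j,b)$, we see that these tuples contribute at most $e^{5\e N+o(N)}r^s\,\E Y^{q-1}$.
This proves \eqref{eq:moment}.

By induction on $q$ and Markov's inequality, we have
\begin{equation}\label{eq:tail}
\PP(Y>e^{7\e N}r^s)\le e^{-q\e N}
\end{equation}
for every fixed $q$ and all large $N$, uniformly in $\tau$, $\gamma$ and $z$.

It remains to treat all triples $(\tau,\gamma,z)$ simultaneously.
Suppose that two triples are at distance $O(e^{-C_1N})$, where curves are compared in the $C^1$ norm.
Then for every $a$ and $t$, the two corresponding orbits of length $N$, and the derivatives along all their segments, differ by
$O(e^{-(C_1-C_2)N})$, where $C_2$ depends only on $\cF$.
Singular values are Lipschitz functions of the matrix, and here they are at most $K^N$.
Thus, if $C_1$ is large in terms of $\cF$ and $s$, and $N$ is large, then the set $E_2$ of the first triple is contained in the set $E_1$ of the second.

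We now require also that $J\ge2$ and $Jc\ge C_1$.
Then a curve in $\Gamma_N(J)$ is determined up to $O(e^{-C_1N})$ in the $C^1$ norm by its Taylor coefficients at $0$ of order less than $J$,
given with precision $e^{-C_1N}$.
So there is a set of $e^{C_3N}$ triples that comes within $O(e^{-C_1N})$ of every triple, and $C_3$ does not depend on $q$.
We choose $q>(C_3+1)/\e$ in \eqref{eq:tail} and apply the Borel--Cantelli lemma.
\end{proof}

We can now prove Theorem \ref{th:dim}.
Fix $a$ such that the conclusion of Proposition \ref{pr:main} holds for all rational $s$, $c$ and $\e$.
Let $f=g_\tau\circ\Phi_a$, and let $\mu$ be any ergodic measure that is smooth along curves.
We show that $\dim\mu=\dim_L\mu$.
In view of Theorem \ref{th:upper}, only the lower bound is needed.

Choose a family of curves satisfying \eqref{eq:uniform}, and let $\sigma\ll\mu$ be the associated measure.
Let $s\in[1,\dim_L\mu]$ and $\e\in(0,1)$ be rational, and write $R_N=R_{N,2}(f)$.
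We cut each $\gamma_w$ into $\lceil e^{2cN}\rceil$ pieces with parameter intervals of equal length, and we reparametrize them affinely by $[0,1]$.
For large $N$, these pieces $\gamma$ belong to $\Gamma_N(J)$, and $\|(f^N\circ\gamma)'\|\ge2e^{cN}$ at the points coming from $\Lambda$.
Averaging Proposition \ref{pr:main} over the pieces and over $w$, we get
\begin{equation}\label{eq:frostman}
\sigma(R_N\cap f^{-N}B(z,r_N))\le e^{7\e N}r_N^s\qquad\text{for all }z\in M.
\end{equation}

Let
\[
B_N=\{x:\mu(B(x,r_N/4))>e^{8\e N}r_N^s\}.
\]
A maximal $r_N/2$-separated subset of $B_N$ has at most $e^{-8\e N}r_N^{-s}$ elements, so \eqref{eq:frostman} gives
$\sigma(R_N\cap f^{-N}B_N)\le e^{-\e N}$.
Let $U$ be a set of positive $\mu$-measure on which $d\sigma/d\mu$ is bounded away from $0$.
Then
\[
\hat\mu\{\hat x:x_{-N}\in U\cap R_N,\ x_0\in B_N\}=O(e^{-\e N}),
\]
and almost every $\hat x$ belongs to only finitely many of these sets.

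For almost every $\hat x$, we have $x_{-N}\in R_N$ for all large $N$.
Indeed, separation holds by Lemma \ref{lm:recurrence}.
The numbers $\phi^s(Df^m(x_{-m}))$ are positive, and by the subadditive ergodic theorem their exponential growth rate is
\[
\lambda_1+\ldots+\lambda_{\lfloor s\rfloor}+(s-\lfloor s\rfloor)\lambda_{\lceil s\rceil}.
\]
This is non-negative, because $s\le\dim_L\mu$.
So these numbers exceed $2e^{-\e N}$ for all $m\le N$ when $N$ is large.

By the ergodic theorem, the times $N_1<N_2<\ldots$ with $x_{-N_i}\in U$ satisfy $N_{i+1}/N_i\to1$.
We have shown that $x_0\notin B_{N_i}$ for all large $i$.
Therefore
\[
\liminf_{r\to0}\frac{\log\mu(B(x_0,r))}{\log r}\ge s-\frac{8\e d}{c}.
\]
The number $c$ does not depend on $\e$ or $s$.
Letting $\e\to0$ and $s\to\dim_L\mu$ completes the proof of Theorem \ref{th:dim}.

\begin{proof}[Proof of Corollary \ref{cr:gibbs}]
An ergodic Gibbs $u$-state $\mu$ is smooth along curves, so $\dim\mu=\dim_L\mu$ by what we have just proved.
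By Ledrappier and Young \cite[Part II, Theorems C$'$ and F]{LY1}, there are numbers $d_i\in[0,1]$, with $d_i=1$ when $\lambda_i=0$, such that
\[
h_\mu(f)=\sum_{\lambda_i>0}d_i\lambda_i=\sum_{\lambda_i<0}d_i|\lambda_i|,\qquad\dim\mu\le\sum_id_i.
\]
If $\dim_L\mu=d$, then all $d_i$ are equal to $1$.
Otherwise, with $\beta$ as in \eqref{eq:beta}, we have
\[
\beta\dim_L\mu\le\beta\sum_id_i=\sum_id_i(\lambda_i+\beta)\le\sum_i\max(\lambda_i+\beta,0)=\beta\dim_L\mu.
\]
This forces $d_i=1$ whenever $\lambda_i>0$.
In both cases, the entropy is the sum of the positive exponents, so $\mu$ is an SRB measure by \cite[Part I]{LY1}.
\end{proof}

\section{Proof of Theorem \ref{th:ac}}\label{sc:ac}

We first show that few orbits can end near a given point while failing to expand a given covector there.
In this section, $r=e^{-C_0N}$, where $C_0$ is a large constant depending only on $\cF$, which is specified below.
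We extend a covector $\xi\in T_z^*M$ to the ambient Euclidean space by orthogonal projection.

Fix $S>0$ and $\e\in(0,1)$, and let $\eta$ be as in Proposition \ref{pr:follow}.
For $f\in\cF$, a unit covector $\xi\in T_z^*M$ and $\kappa\in\{1,2,3\}$, let $G_\kappa(f,z,\xi)$ be the set of $(N,\eta,\kappa)$-separated points $x$ such that
\[
\dist(f^Nx,z)\le2r/\kappa,\qquad\|\xi\circ Df^N(x)\|\le e^{\e N}/\kappa,
\]
and
\[
|\det Df^m(f^jx)|\ge\kappa e^{mS-\e N}\qquad\text{whenever }0\le j\le j+m\le N.
\]
We put $u=\min(S,1)$, $\alpha=u/(8d^2\log K)$ and $c(S)=\alpha u/2$.

\begin{prp}\label{pr:covector}
There is a constant $C\ge2$ depending only on $\cF$ such that the following holds for almost every $a$ if $\e<c(S)/C$.
For all large $N$ and all $\tau$, $z$ and $\xi$, we have
\[
\vol G_2(g_\tau\circ\Phi_a,z,\xi)\le e^{-c(S)N}r^d.
\]
\end{prp}

\begin{proof}
Fix $\tau$, $z$ and $\xi$, and let $Y=\vol G_1(f_a,z,\xi)$.
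We estimate $\E Y^q$ by the decomposition in the proof of Proposition \ref{pr:main},
with $q$ points of $M$ in place of $\gamma(t_1),\ldots,\gamma(t_q)$, and we keep the notation of that proof.
It gives
\[
\E Y^q\le e^{o(N)}\Delta\,\E Y^{q-1},
\]
where $\Delta$ is any common upper bound for two quantities.
The first is the volume of the set of possible $x_0$ when there is no free index.
The second is the measure of a set, not depending on $a_b$, that contains the possible pairs $(y,Q)$ when the last free index is $j=N-m$.
We show that we can take
\begin{equation}\label{eq:Delta}
\Delta=e^{O(\e N)-2c(S)N}r^d.
\end{equation}
Here the implied constant depends only on $\cF$; note that $r^{-\e}=e^{C_0\e N}$.

If there is no free index, then $x_0\in W(f_a,\Omega,N,z,2r)$ and $|\det Df_a^N(x_0)|\ge e^{SN-\e N}$.
By \eqref{eq:follow1} with $s=d$, these points have volume at most $e^{O(\e N)-SN}r^d$.

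If there is a free index, then \eqref{eq:broken} shows that
\begin{equation}\label{eq:y}
y\in W(h,\Omega,m,z,2r),\qquad|\det Dh^m(y)|\ge2^{-d}e^{mS-\e N}.
\end{equation}
These points $y$ have volume at most $e^{O(\e N)-mS}r^d$, and $\|Q\|\le2$.
This is enough if $m\ge\alpha N$.

Suppose that $m<\alpha N$.
We fix $y$ satisfying \eqref{eq:y} and estimate the measure of the set of possible $Q$.
Put $\zeta=\xi\circ Dh^m(y)$.
All singular values of $Dh^m(y)$ are at most $K^m$, so \eqref{eq:y} gives a lower bound for the smallest one, and we obtain
\[
\|\zeta\|\ge2^{-d-1}e^{-\e N}K^{-dm}\ge2^{-d-1}e^{-\e N-uN/(8d)}.
\]
On the other hand, $j\ge7N/8$, so
\[
\|Dh^j(x_0)\|\ge|\det Dh^j(x_0)|^{1/d}\ge e^{7uN/(8d)-\e N}.
\]
Let $v$ be a unit vector in the direction of a longest axis of the image of the unit ball under $Dh^j(x_0)$.
Neither $\zeta$ nor $v$ depends on $Q$.
Since $\xi\circ Df_a^N(x_0)=\zeta\circ Q\circ Dh^j(x_0)$ has norm at most $e^{\e N}$, we have
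\[
|\zeta(Qv)|\le2^{d+1}e^{3\e N-3uN/(4d)}\|\zeta\|.
\]
Thus $Q$ lies in a slab, whose intersection with $\{\|Q\|\le2\}$ has measure $O(e^{3\e N-3uN/(4d)})$.
As $3u/(4d)\ge2c(S)$, this proves \eqref{eq:Delta}.

If $C$ is large enough, then Markov's inequality yields
\[
\PP(Y>e^{-c(S)N}r^d)\le e^{-qc(S)N/2}
\]
for every fixed $q$ and all large $N$.
As before, there is a set of $e^{O(N)}$ triples $(\tau,z,\xi)$, independent of $a$ and $q$, such that the set $G_2$ of any triple is
contained in the set $G_1$ of one of these.
We take $q$ large and apply the Borel--Cantelli lemma.
\end{proof}

We now specify $C_0$.
Suppose that $x\in G_3(f,z,\xi)$ and $f^Nx=z$.
All determinants in the definition of $G_3$ are at least $e^{-N}$.
Hence the norm of $Df^N(x)^{-1}$, as well as the $C^2$ norms of $f,\ldots,f^N$, are at most $e^{O(N)}$ with a constant depending only on $\cF$.
We choose $C_0$ large compared with this constant.
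By the inverse function theorem, for large $N$, the map $f^N$ has an inverse branch on $B(z,r)$ that sends $z$ to $x$.
On its image, orbits of length $N$, derivatives along them and their determinants differ from those of $x$ by at most $e^{-2N}$.
Therefore this image is contained in $G_2(f,z,\xi)$, and its volume is comparable to $r^d/|\det Df^N(x)|$.
Different points $x$ give disjoint images, because $B(z,r)$ is connected.
We conclude that
\begin{equation}\label{eq:branches}
\sum_{x\in G_3(f,z,\xi)\cap f^{-N}(z)}\frac1{|\det Df^N(x)|}=O\big(r^{-d}\vol G_2(f,z,\xi)\big).
\end{equation}

To prove Theorem \ref{th:ac}, fix $a$ such that the conclusion of Proposition \ref{pr:covector} holds for all admissible rational $S$ and $\e$.
Let $\mu$ be an ergodic SRB measure of $f=g_\tau\circ\Phi_a$ with
\[
S_0=\lambda_1+\ldots+\lambda_d=\int\log|\det Df|\,d\mu>0.
\]
Assume that $\mu$ is not absolutely continuous.
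The critical set is $\mu$-null, so $f$ maps the absolutely continuous part of $\mu$ to an absolutely continuous measure.
This part is therefore invariant, and it vanishes by ergodicity.
Hence $\mu$ is singular.

Let $\xi_x$ be the covector field given by Theorem \ref{th:DR}.
By Section \ref{sc:curves}, the covector $\xi_{x_0}$ vanishes on $E^u(\hat x)$ for $\hat\mu$-almost every $\hat x$.
The remaining Oseledets spaces have non-positive exponents, and the angles in the Oseledets splitting decay subexponentially.
Thus
\begin{equation}\label{eq:slow}
\|\xi_{x_0}\circ Df^N(x_{-N})\|\le e^{o(N)}.
\end{equation}

Choose rational $S$ and $\e$ with $|S-S_0|<\e/2$ and $0<\e<c(S)/C$.
By Lemma \ref{lm:recurrence}, \eqref{eq:slow}, Theorem \ref{th:folding} and the ergodic theorem, almost every $\hat x$ satisfies
\begin{equation}\label{eq:typical}
\begin{gathered}
x_{-N}\in G_3(f,x_0,\xi_{x_0}),\qquad|\det Df^N(x_{-N})|\le e^{(S_0+\e)N},\\
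\pi(x_{-1})\cdots\pi(x_{-N})\le e^{-(S_0-\e)N}
\end{gathered}
\end{equation}
for all large $N$.
Hence, for every large $N$, there is a point $z$ such that \eqref{eq:typical} has conditional probability at least $1/2$ given $x_0=z$.
The product in \eqref{eq:typical} is the conditional probability of the point $x_{-N}$ given $x_0$.
So at least $e^{(S_0-\e)N}/2$ different points of $f^{-N}(z)$ satisfy \eqref{eq:typical}, and the left hand side of \eqref{eq:branches} is at least $e^{-2\e N}/2$.
By Proposition \ref{pr:covector}, the right hand side is $O(e^{-c(S)N})$.
Since $2\e<c(S)$, this is impossible for large $N$, and Theorem \ref{th:ac} is proved.

\end{document}
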